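\documentclass[12pt]{article}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\title{Landau's criterion in the thermodynamic limit for a Bose gas with three-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Landau's linear lower bound on the excitation spectrum for a three dimensional Bose gas in the continuum, at fixed density and fixed small coupling, uniformly in the volume. The particles interact through the algebraically decaying two-body and three-body potentials for which a Jastrow function of Reatto--Chester type is the exact ground state. The critical velocity is given by Bogoliubov's dispersion law, up to an error that vanishes with the coupling. At small momenta the bottom of the spectrum is a phonon branch, whose slope $c_s$ we find exactly. In particular, the spectral gap on a torus of side length $L$ is asymptotic to $2\pi c_s/L$.
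\end{abstract}

\section{Introduction}
We consider $N$ bosons on the torus $\Lambda:=\R^3/L\mathbb{Z}^3$, with the Hamiltonian
\begin{align}\label{Eq:H}
H_N:=-\sum_{i}\Delta_{x_i}+\sum_{i<j}V_2(x_i-x_j)+\sum_{i<j<k}V_3(x_i,x_j,x_k)
\end{align}
on $L^2_{\mathrm{sym}}(\Lambda^N)$. The potentials are translation invariant, so the eigenfunctions can be labelled by their total momentum $P\in\Lambda^*:=\frac{2\pi}{L}\mathbb{Z}^3$. Let $E_N(P)$ be the lowest energy at momentum $P$, measured from the ground state energy. Landau's explanation of superfluidity \cite{La} rests on the bound
\begin{align}\label{Eq:Landau}
E_N(P)\geq v|P|,
\end{align}
with a velocity $v>0$ that does not depend on the volume, and Bogoliubov's approximation \cite{Bo} was devised to account for it. For dilute gases with a repulsive three-body interaction, the ground state energy has been found to leading order by Nam, Ricaud and Triay \cite{NRT1,NRT2}, and to second order in the Gross--Pitaevskii regime by Brooks \cite{Br}. The excitation spectrum is raised as an open problem in \cite{NRT3}, and it lies below the resolution of the expansion in \cite{Br}.

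For two-body interactions, Bogoliubov's spectrum has been derived in the mean-field regime \cite{Se,DN}, in the Gross--Pitaevskii regime \cite{BBCS} and somewhat beyond \cite{BCS}. In all these results the size of the box is tied to the density or to the coupling. In the thermodynamic limit, where only $L$ and $N$ grow, a positive critical velocity was conjectured by Cornean, Derezi\'nski and Zi\'n \cite{CDZ}. Condensation has recently been obtained in this limit \cite{OAI}, and corrections to the phonon dispersion have been computed in perturbation theory \cite{DP}, but neither gives a lower bound on the spectrum. Apart from solvable one dimensional models \cite{Li,Su}, we know of no earlier proof of Eq.~(\ref{Eq:Landau}) in the thermodynamic limit for a continuum gas with phonons.

We prove Eq.~(\ref{Eq:Landau}) for the following interactions. Given a length $R>0$, let
\begin{align}\label{Eq:u}
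u(x):=\frac{1}{|\Lambda|}\sum_{p\in\Lambda^*\setminus\{0\}}\widehat u(p)e^{ip\cdot x},\qquad
\widehat u(p):=\frac{1}{(1+|p|^2)^4\,(1-e^{-R|p|})},
\end{align}
and, for a coupling constant $g>0$,
\begin{align}\label{Eq:V}
V_2:=-g\Delta u+\frac{g^2}{2}|\nabla u|^2,\qquad
V_3(x,y,z):=\frac{g^2}{2}\sum_{\mathrm{cyclic}}\nabla u(x-y)\cdot\nabla u(x-z).
\end{align}
Uniformly in $L$, the function $u$ is bounded and decays like $|x|^{-2}$, while $|\nabla u|\lesssim |x|^{-3}$ and $|V_2|\lesssim|x|^{-4}$. The ground state of $H_N$ has energy zero and is the Jastrow function
\begin{align*}
\Psi_N:=\mathrm{const}\cdot\prod_{i<j}e^{-\frac g2u(x_i-x_j)}.
\end{align*}
Reatto and Chester \cite{RC} argued that a Bose liquid with phonons has a ground state with just this $|x|^{-2}$ tail. The Hamiltonians belonging to Jastrow functions go back to \cite{CM}, and they were proposed as models of superfluids by Kane, Kivelson, Lee and Zhang \cite{KKLZ}. Their excited states are not known explicitly.

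Let $\kappa:=gN/|\Lambda|$. At weak coupling, Bogoliubov's approximation for Eq.~(\ref{Eq:H}) gives the dispersion law
\begin{align}\label{Eq:e}
e(p):=\sqrt{|p|^4+2\kappa|p|^4\widehat u(p)+\kappa^2|p|^4\widehat u(p)^2}=|p|^2\big(1+\kappa\widehat u(p)\big).
\end{align}
The term with $\kappa^2$ comes from $V_3$, and it alone is responsible for sound. The speed of sound and Landau's velocity are
\begin{align*}
c_s:=\lim_{p\to0}\frac{e(p)}{|p|}=\frac{\kappa}{R},\qquad v_{\mathrm L}:=\inf_{p\in\R^3\setminus\{0\}}\frac{e(p)}{|p|}>0 .
\end{align*}
Thus $c_s$ is proportional to the density, as is expected for the dilute three-body gas. We have $v_{\mathrm L}=c_s$ for $\kappa\leq R/2$. For large $\kappa$ the function $e$ has a roton minimum and $v_{\mathrm L}<c_s$.

\begin{thm}\label{Th:Landau}
There is a universal constant $R_0$ with the following property. For $R\geq R_0$ and $0<\kappa_1<\kappa_2$ there exist $g_0,C>0$ such that, for all $0<g\leq g_0$, all $L\geq R$ and all $N$ with $\kappa\in[\kappa_1,\kappa_2]$, every eigenvalue $E>0$ of $H_N$ with total momentum $P$ satisfies
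\begin{align}\label{Eq:Main}
E\geq\min\Big\{\big(1-Cg^{\frac16}\big)\,v_{\mathrm L}\max\Big\{|P|,\frac{2\pi}{L}\Big\},\ g^{-\frac16}\Big\}.
\end{align}
Furthermore, for every $K>0$ there is a $C_K$, independent of $g$, $N$ and $L$, such that
\begin{align}\label{Eq:Upper}
E_N(P)\leq e(P)+C_K\,g|P|^2\qquad\text{for }0<|P|\leq K.
\end{align}
\end{thm}

\begin{rem}
The coupling $g$ and the density $\kappa/g$ stay fixed as $L\to\infty$. By Eq.~(\ref{Eq:Upper}), the velocity in Eq.~(\ref{Eq:Main}) is sharp as $g\to0$. Some restriction on the energy is unavoidable, since a Galilean boost of $\Psi_N$ has $E/|P|=2\pi/L$.

The potentials in Eq.~(\ref{Eq:V}) are special. They are matched to one another, $V_3$ has no sign, and $V_3$ just fails to be integrable. We use that $\Psi_N$ is explicit, and we work at weak coupling rather than at low density. Hence Theorem~\ref{Th:Landau} does not settle Eq.~(\ref{Eq:Landau}) for the compactly supported potentials of \cite{NRT3,Br,CDZ}.
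\end{rem}

\textbf{Proof strategy of Theorem \ref{Th:Landau}.} We regard an eigenfunction of $N$ particles as a function of one particle with values in the space of the other $N-1$. By Bose symmetry, its Fourier coefficient at $p\neq0$ almost solves the eigenvalue equation for $N-1$ particles, with the momentum lowered by $p$ and the energy lowered by $e(p)$. The errors are again proportional to $|p|$, and we obtain
\begin{align*}
E_N(P)\geq E_{N-1}(P-p)+(1-o(1))\,e(p)\qquad\text{for some }p\neq0 .
\end{align*}
Iterating this inequality gives Eq.~(\ref{Eq:Main}). Differentiating a diffusion equation to bound its spectrum is the idea of Bakry and \'Emery \cite{BE} and of Helffer and Sj\"ostrand \cite{HS}, see \cite{BCDP} for particle systems. Our norm is dual to the modulated energy, and the main error term is the commutator familiar from \cite{Ser}.

The errors are controlled by the local force and the local density. In a large box there are always regions where these are far from typical, so we need local operator inequalities which also cover large voids and dense clusters. The square of the force turns out to be subharmonic, apart from a source term and a damping term which are both proportional to the density. Testing with a Green function that is killed on the particles makes the source harmless. The density is then controlled by a contraction argument across length scales.

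With one further commutator estimate, the method gives the exact slope of the spectrum at fixed coupling. Let $\rho_P:=\sum_je^{iP\cdot x_j}$, and let $S_N(P):=N^{-1}\|\rho_P\Psi_N\|^2$ be the static structure factor.

\begin{thm}\label{Th:Sound}
Under the assumptions of Theorem~\ref{Th:Landau} we have, for $0<|P|\leq1$,
\begin{align*}
E_N(P)=c_s|P|\Big(1+O\big(|P|^{\frac1{40}}\big)\Big),\qquad S_N(P)=\frac{|P|}{c_s}\Big(1+O\big(|P|^{\frac1{40}}\big)\Big),
\end{align*}
and the spectral gap of $H_N$ equals $\frac{2\pi c_s}{L}\big(1+O(L^{-\frac1{40}})\big)$. The errors are uniform in $g$, $N$ and $L$.
\end{thm}

Thus Feynman's relation $E_N(P)\approx|P|^2/S_N(P)$ \cite{Fe} becomes exact at small momenta. Since $\Psi_N^2$ is the Gibbs measure of a smeared Riesz gas \cite{Le}, Theorem~\ref{Th:Sound} also shows that this gas is hyperuniform, and it gives the relaxation time of its Langevin dynamics on symmetric observables.

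\textbf{Outline.} Subsection~\ref{Sec:GS} introduces the ground state representation. The force is estimated in Section~\ref{Sec:Force} and the density in Section~\ref{Sec:Density}. Section~\ref{Sec:Lower} contains the recursion in the particle number and the lower bounds. In Section~\ref{Sec:Upper} we prove Eq.~(\ref{Eq:Upper}) and complete the proof of Theorem~\ref{Th:Sound}. Elementary kernel estimates are collected in Appendix~\ref{Sec:App}.

\subsection{The Ground State Representation}\label{Sec:GS}
Constants $c,C>0$ may depend on $R,\kappa_1,\kappa_2$, but not on $g,N,L$, and $\asymp$ denotes comparability up to such constants. We always assume that $g$ is small, and we allow $\kappa\in[\kappa_1/2,\kappa_2]$. Kernels on $\R^3$ are identified with their periodizations, $B_z$ is the unit ball around $z$, and $\langle x\rangle:=(1+|x|^2)^{1/2}$.

Let $\mathcal U:=g\sum_{i<j}u(x_i-x_j)$, and let $\E$ be the expectation in the probability measure $\Psi_N^2\propto e^{-\mathcal U}$. We define
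\begin{align*}
\nu:=g\sum_i\delta_{x_i},\qquad\Phi:=u*\nu,\qquad F:=\nabla\Phi .
\end{align*}
The mean of $\nu$ is $\kappa$, and $\nabla_i\mathcal U=F(x_i)$ because $\nabla u(0)=0$. The potential in Eq.~(\ref{Eq:H}) equals $\sum_i(\frac14|\nabla_i\mathcal U|^2-\frac12\Delta_i\mathcal U)$. Hence $H_N$ is unitarily equivalent to
\begin{align*}
\cL=\cL_N:=\Psi_N^{-1}H_N\Psi_N=\sum_i\big(-\Delta_i+F(x_i)\cdot\nabla_i\big),
\end{align*}
whose quadratic form is $\cE(h):=\E\sum_i|\nabla_ih|^2$. For Lipschitz vector fields $\xi_i$ on $\Lambda^N$, expanding $\E\sum_i|\nabla_ih-\xi_ih|^2\geq0$ gives the operator inequality
\begin{align}\label{Eq:Hardy}
\sum_i\Big(\xi_i\cdot F(x_i)-\dv_i\xi_i-|\xi_i|^2\Big)\leq\cL .
\end{align}
For a bounded function $X\geq0$ on $\Lambda^N$ we put
\begin{align*}
[X]:=\inf\{a\geq0:\ X\leq a(1+\cL)\}.
\end{align*}
Both $[X]$ and $[X^2]^{1/2}$ satisfy the triangle inequality, and $[X]\leq[X^2]^{1/2}$. For a translation covariant field $X(z)$, such as $|F(z)|^2$, the number $[X]:=[X(z)]$ does not depend on $z$. In particular, convolving the field with a kernel $k$ increases either norm at most by the factor $\|k\|_1$.

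Let $\pi_t$ be the Poisson kernel, with $\widehat\pi_t=e^{-t|p|}$, and define
\begin{align*}
J:=\pi_R,\quad\cA:=(1-\Delta)^4,\quad\widehat\phi:=(1+|p|^2)^{-4},\quad\widehat\theta:=\big(1+\tfrac14|p|^2\big)^{-8},\quad\omega:=\phi*\theta .
\end{align*}
These kernels are probability densities, and we use Lemma~\ref{Lem:Kernels} for their properties without further mention. We write $m:=1/\widehat u$, with $m(0):=0$. By Eq.~(\ref{Eq:u}),
\begin{align}\label{Eq:Poisson}
\nu-\kappa=\cA(\Phi-J*\Phi)=(\cA-1)\Phi+b,\qquad b:=\Phi-(\cA J)*\Phi .
\end{align}
For a test function $G\in H^3$, this reads
\begin{align}\label{Eq:Pairing}
\int G\dd\nu=\int G\,(\kappa+b)-\sum_{j=1}^4\binom4j\int\nabla^{j-1}G:\nabla^{j-1}\dv F .
\end{align}

\section{Local Bound on the Force}\label{Sec:Force}
In this Section we bound the smeared force $\overline F:=\omega*F$ in terms of $\cL$, without any information on the local density $n:=\omega*\nu$. We use the quantities
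\begin{align*}
\Gamma:=\sum_{j=1}^4|\nabla^jF|^2+|\nabla b|^2,\qquad D(z):=\int_{\R^3}e^{-|y-z|/2}\Big(|F(y)|^2\,\nu(\mathrm dy)+\Gamma(y)\dd y\Big),
\end{align*}
and the kernel $J_0:=J-j_0$ on $\Lambda$, where $j_0:=\frac12\min_\Lambda J\geq cL^{-4}$. The following Lemma~\ref{Lem:Weighted} expresses the subharmonicity of $|\overline F|^2$, and it fixes $R_0$.

\begin{lem}\label{Lem:Weighted}
Let $R\geq R_0$. Let $w(z)>0$ be a Lipschitz function of $z\in\Lambda$ and of the configuration, bounded by a constant $\overline w$, with $|\nabla_zw|\leq\frac6Rw$. Assume that $\chi:=\phi*\omega*w$ satisfies $|\nabla_i\chi(z)|\leq Cg\chi(z)$ at $z=x_i$, where $\nabla_i$ acts on the configuration only. Then
\begin{align}\label{Eq:Weighted}
c\int wD+\int(w-J_0*w)\,|\overline F|^2\leq Cg\Big(\overline w\,\cL+\int wn\Big).
\end{align}
\end{lem}
\begin{proof}
For $R\geq24$ we have $\chi\asymp w$ and $|\nabla^j\chi|\leq C'R^{-1}\chi$ for $1\leq j\leq4$, with a universal $C'$. We apply Eq.~(\ref{Eq:Hardy}) with $\xi_i:=\frac1{2\overline w}\chi(x_i)F(x_i)$. The divergence of $F(x_i)$ with respect to $x_i$ is $(\dv F)(x_i)-g\Delta u(0)$. After multiplication by $4g\overline w$ we therefore obtain
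\begin{align}\label{Eq:Weighted1}
\int\chi|F|^2\dd\nu-2\int\dv(\chi F)\dd\nu\leq4g\overline w\,\cL+Cg\int\chi(1+|F|)\dd\nu .
\end{align}
By Eq.~(\ref{Eq:Poisson}), the second term on the left equals $2\int\chi F\cdot\big((\cA-1)F+\nabla b\big)$.

For $1\leq j\leq4$, expand $2\nabla^j(\chi F):\nabla^jF-\nabla^j\chi:\nabla^j|F|^2$ by the Leibniz rule. The terms with an undifferentiated factor $F$ cancel. Apart from $2\chi|\nabla^jF|^2$, every remaining term contains a derivative of $\chi$ and two derivatives of $F$ of orders between $1$ and $j$. Hence, for $R_0$ large enough,
\begin{align*}
2\int\chi F\cdot(\cA-1)F\geq\int|F|^2(\cA-1)\chi+\int\chi\sum_{j=1}^4|\nabla^jF|^2 .
\end{align*}
Furthermore $2F\cdot\nabla b=|F|^2-|(\cA J)*F|^2+|\nabla b|^2$ and $\cA\chi=\omega*w$, so that
\begin{align}\label{Eq:Weighted2}
-2\int\dv(\chi F)\dd\nu\geq\int\chi\Gamma+\int(\omega*w)|F|^2-\int\chi\,|(\cA J)*F|^2 .
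\end{align}
By Jensen's inequality, the middle term is at least $\int w|\overline F|^2$. For the last term, define $J'$ by $\omega*J'=\cA J$. Since $1/\widehat\omega$ is a polynomial, $J'-J$ is a linear combination of derivatives of $J$, and $J'\geq\frac12J\geq j_0$ for $R_0$ large enough. As $\overline F$ has mean zero, we have $(\cA J)*F=(J'-j_0)*\overline F$. Using Jensen's inequality again and $(J'-j_0)*\chi=J_0*w$, we find
\begin{align*}
\int\chi\,|(\cA J)*F|^2\leq\int(J_0*w)|\overline F|^2 .
\end{align*}
We insert these bounds in Eq.~(\ref{Eq:Weighted1}) and absorb the term with $|F|$ on the right. The claim follows, since $\int\chi\dd\nu\leq C\int wn$ and $\int wD\leq C\int\chi(|F|^2\dd\nu+\Gamma)$.
\end{proof}

The next Lemma says that $D$ controls the force wherever there are particles.

\begin{lem}\label{Lem:Sampling}
For every configuration we have the pointwise bounds
\begin{align*}
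n|\overline F|^2\leq C(1+|\overline F|)D,\qquad|\phi*F|\leq C+|\overline F|+\frac{CD}{1+n}.
\end{align*}
\end{lem}
\begin{proof}
We work at the origin. For $\sigma\in\{\phi,\omega\}$, let $F_\sigma:=\int_{\R^3}\sigma F$ and $b_\sigma:=\int_{\R^3}\sigma b$. The Poincar\'e inequality for the weight $e^{-|y|/2}$ gives
\begin{align*}
\int_{\R^3}\sigma\big(|F-F_\sigma|^2+|b-b_\sigma|^2\big)+|F_\phi-F_\omega|^2\leq CD .
\end{align*}
The function $G:=\sigma(F-F_\sigma)$ has integral zero, so we may replace $\kappa+b$ by $b-b_\sigma$ in Eq.~(\ref{Eq:Pairing}). Since $|\nabla^j\sigma|\leq C\sigma$, this yields $|\int G\dd\nu|\leq CD$. Using $\int\sigma\dd\nu\asymp n$, we obtain
\begin{align*}
n|F_\sigma|\leq C\int\sigma|F|\dd\nu+CD\leq C\sqrt{nD}+CD .
\end{align*}
For $\sigma=\omega$, multiplying by $|\overline F|$ gives the first claim. For $\sigma=\phi$ we get the second claim if $n\geq1$. If $n<1$, it follows from $|F_\phi-F_\omega|\leq C\sqrt D$.
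\end{proof}

We now choose $w$ as a Green function of the random walk with step distribution $J_0$, killed where the density is positive. The total mass that is killed is bounded, and this will bound the term $\int wn$ in Eq.~(\ref{Eq:Weighted}).

\begin{thm}\label{Th:Force}
For $1\leq r\leq L$ and $z\in\Lambda$ we have
\begin{align}\label{Eq:Force}
\big(\pi_r*|\overline F|^2\big)(z)\leq Cg\big(1+r^{-2}\cL\big).
\end{align}
Furthermore, $[D]\leq Cg(1+[n])$.
\end{thm}
\begin{proof}
We may assume $z=0$ and $r\geq R$. For a small constant $\epsilon\in(0,1)$ let
\begin{align*}
\Omega:=1+J*|\phi*F|,\qquad k:=\frac{\epsilon n}{\Omega},\qquad s:=\frac{1+k/2}{1+k}\leq1 .
\end{align*}
We have $\overline F=\theta*\phi*F$ and, by Eq.~(\ref{Eq:Poisson}), $\nabla n=(\cA\theta)*\phi*(F-J*F)$. Therefore
\begin{align}\label{Eq:Omega}
|\overline F|+|\nabla n|\leq C\Omega .
\end{align}
Since $|\nabla\Omega|\leq\frac2R\Omega$, it follows that $|\nabla k|\leq\frac2R(1+k)$ for small $\epsilon$. We define $\psi$ and $w$ by
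\begin{align}\label{Eq:Green}
\psi=\pi_r+J_0*(s\psi),\qquad w:=\frac{\psi}{1+k}.
\end{align}
The first equation is solved by a Neumann series, as $\int_\Lambda J_0<1$. In Fourier space we find
\begin{align}\label{Eq:GreenBound}
\psi\leq\sum_{l\geq0}J_0^{*l}*\pi_r\leq\frac1{j_0|\Lambda|^2}+\frac1{|\Lambda|}\sum_{p\neq0}\frac{e^{-r|p|}}{1-e^{-R|p|}}\leq\frac C{r^2}.
\end{align}
From Eq.~(\ref{Eq:Green}) and $\frac12J\leq J_0\leq J$ we read off that $|\nabla\psi|\leq\frac4R\psi$ and $J*\psi\leq4\psi$. In particular $|\nabla w|\leq\frac6Rw$. Moreover
\begin{align}\label{Eq:Killing}
w-J_0*w=\pi_r+\tfrac12J_0*(kw)-kw,\qquad\int kw\leq2,
\end{align}
where the inequality follows by integrating the identity.

Next we check the dependence on the configuration. Since $|\nabla^2u|\leq CJ$, both $|\nabla_in(z)|$ and $|\nabla_i\Omega(z)|$ are at most $CgJ(z-x_i)$. Hence
\begin{align*}
|\nabla_is(z)|\leq\frac{|\nabla_ik(z)|}{1+k(z)}\leq CgJ(z-x_i).
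\end{align*}
We differentiate Eq.~(\ref{Eq:Green}) and use that $\sum_{l\geq1}J_0^{*l}\leq C$, which is Eq.~(\ref{Eq:GreenBound}) for $r=R$. This gives
\begin{align*}
\|\nabla_i\psi\|_\infty\leq C\int\psi|\nabla_is|\leq Cg\,(J*\psi)(x_i)\leq Cg\,\psi(x_i),
\end{align*}
and so $|\nabla_iw(z)|\leq Cg\frac{\psi(x_i)+\psi(z)}{1+k(z)}$. Between $z$ and $x_i$, the functions $\psi$ and $1+k$ change at most by the factor $e^{4|z-x_i|/R}$. Integration against $\phi*\omega$ therefore yields $|\nabla_i\chi(z)|\leq Cg\chi(z)$ at $z=x_i$.

Thus Lemma~\ref{Lem:Weighted} applies, with $\overline w=Cr^{-2}$. By Lemma~\ref{Lem:Sampling} and Eq.~(\ref{Eq:Omega}) we have $k|\overline F|^2\leq C\epsilon D$. Fixing $\epsilon$ small enough and using Eq.~(\ref{Eq:Killing}), we arrive at
\begin{align}\label{Eq:Force1}
c\int wD+\int\Big(\pi_r+\tfrac12J_0*(kw)\Big)|\overline F|^2\leq Cg\Big(r^{-2}\cL+\int wn\Big).
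\end{align}
Finally $J*(kw)\leq4\psi\leq4(1+n)w$. Together with the second bound in Lemma~\ref{Lem:Sampling} and $\int kw\leq2$, this shows
\begin{align*}
\epsilon\int wn=\int kw+\int\big(J*(kw)\big)\,|\phi*F|\leq C+C\int\big(J_0*(kw)\big)|\overline F|^2+C\int wD .
\end{align*}
For small $g$ the last two terms are absorbed on the left of Eq.~(\ref{Eq:Force1}), which proves Eq.~(\ref{Eq:Force}). The bound on $[D]$ follows from Lemma~\ref{Lem:Weighted} with $w=J$, Eq.~(\ref{Eq:Force}) and $D(0)\leq C\int JD$.
\end{proof}

\section{Decay of Density Fluctuations}\label{Sec:Density}
A small force does not yet force the density to be close to $\kappa$, since the density could drift slowly over many length scales. We exclude this by showing that the force decays under averaging.

Let $\beta$ be a real radial Schwartz function with $\widehat\beta=1$ for $|p|\leq1$ and $\widehat\beta=0$ for $|p|\geq2$, and let $\beta_r:=r^{-3}\beta(\cdot/r)$. In this Section $r$ and $s$ are integer powers of $2$. We define
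\begin{align*}
\Phi_r:=\beta_r*\Phi,\qquad F_r:=\beta_r*F,\qquad\nu_r:=\beta_r*(\nu-\kappa),\qquad\alpha(r):=\big[|F_r|^2\big].
\end{align*}
These fields vanish for $r>L$. For $r\geq1$ we have $|F_r|^2\leq C\pi_r*|\overline F|^2$, because $1/\widehat\omega$ is a polynomial. Hence Theorem~\ref{Th:Force} gives
\begin{align}\label{Eq:Fr}
|F_r(0)|^2\leq Cg(1+r^{-2}\cL)\qquad\text{for }r\geq1 .
\end{align}
For $r\geq2$, the field $\nu_r-\nu_{2r}$ is obtained from $F_{r/2}$ by the multiplier
$-ip|p|^{-2}m(p)\big(\widehat\beta(rp)-\widehat\beta(2rp)\big)$, whose kernel is bounded by $C\pi_r$. Consequently
\begin{align}\label{Eq:nur}
[\nu_r^2]^{\frac12}\leq C\sum_{s\geq r/2}\alpha(s)^{\frac12}\qquad\text{for }r\geq2 .
\end{align}
The following Lemma controls the nonlinear part of the force acting on the particles in a region of size $r$. Short distances contribute little, because action equals reaction.

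\begin{lem}\label{Lem:Stress}
For $64\leq r\leq L$, the vector $Q_r:=\int\beta_rF\dd(\nu-\kappa)$ satisfies
\begin{align*}
\big[|Q_r|\big]\leq C\Big([\nu_{r/16}^2]+\sum_{1\leq s\leq r}\frac sr\,\alpha(s)+\frac{[D]}r\Big).
\end{align*}
\end{lem}
\begin{proof}
We have $Q_r=\mathcal B(\Phi,\Phi)$ for the symmetric bilinear form $\mathcal B$ with the symbol
\begin{align*}
\frac i2\,\widehat\beta\big(r(p+q)\big)\big(p\,m(q)+q\,m(p)\big).
\end{align*}
Since $\Phi_s\to\Phi$ in $H^5$ as $s\to0$, we can write
\begin{align*}
Q_r=\int\beta_rF_{r/16}\,\nu_{r/16}+\sum_{s\leq r/32}\mathcal B(\Phi_s-\Phi_{2s},\Phi_s+\Phi_{2s}).
\end{align*}
The first term is at most $C\int\pi_r(|F_{r/16}|^2+\nu_{r/16}^2)$. In the term with index $s$, only frequencies with $\frac1{2s}\leq|p|\leq\frac2s$, $|q|\leq\frac2s$ and $|p+q|\leq\frac2r\leq\frac1{16s}$ occur. We may thus insert the factor $\widehat\beta(16s(p+q))$, on whose support $|p+q|\leq|p|/4$. As $m$ is even,
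\begin{align*}
p\,m(q)+q\,m(p)=(p+q)\,m(q)+q\int_0^1(p+q)\cdot\nabla m\big(-q+t(p+q)\big)\dd t .
\end{align*}
The factor $p+q$ turns $\beta_r$ into $\nabla\beta_r$. What remains is a smooth symbol in $(p,q)$, localized at the scale $1/s$ and of size $m(1/s)$, whose kernel is bounded by $Cm(1/s)\,\pi_s\otimes\pi_s$.

For $s\geq2$ we express both factors $\Phi$ through $F_{s/2}$, which gains $s^2$, and we use $m(1/s)\leq C/s$. For $s\leq1$ we express them through $\nabla^4F$, which gains $s^{10}$, and we use $m(1/s)\leq Cs^{-8}$. Hence the term with index $s$ is bounded by
\begin{align*}
C\frac sr\int\pi_{r+s}|F_{s/2}|^2\quad\text{if }s\geq2,\qquad\qquad C\frac{s^2}r\int\pi_{r+s}\Gamma\quad\text{if }s\leq1 .
\end{align*}
Since $\int\pi_{r+s}\Gamma\leq C\int\pi_{r+s}D$, summing over $s$ concludes the proof.
\end{proof}

\begin{thm}\label{Th:Density}
Let $\eta:=g^{1/3}$. Then $[\nu(B_0)^2]\leq C$, $[D]\leq Cg$ and
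\begin{align*}
\big[|F_r|^2\big]+[\nu_r^2]\leq C\min\{\eta^2,r^{-\frac12}\}\qquad\text{for }r\geq2 .
\end{align*}
\end{thm}
\begin{proof}
Let $A:=\max_{r\geq1}r^{1/2}\alpha(r)$ and $M:=[\nu(B_0)^2]^{1/2}$, which are finite for given $N$ and $L$. By Eq.~(\ref{Eq:nur}) we have $[\nu_r^2]\leq CAr^{-1/2}$. Choose a non-negative Schwartz function $\zeta_0$ with $\zeta_0\geq1$ on $B_0$ and Fourier support in $\{|p|\leq\frac12\}$. Then $\nu(B_0)\leq\int\zeta_0\dd\nu=\int\zeta_0(\kappa+\nu_2)$, and therefore
\begin{align}\label{Eq:M}
M\leq C(1+\sqrt A).
\end{align}
Covering by unit balls gives $[n]+[\pi_r*\nu]\leq CM$ for $r\geq1$. In particular $[D]\leq Cg(1+M)$ by Theorem~\ref{Th:Force}.

Let $64\leq r\leq L$ and $0<\epsilon<1$, and abbreviate $X:=F_r(0)$. Since $|\nabla^2u|\leq C\pi_1$ and $|p|^2\widehat u(p)\leq C|p|$, we have
\begin{align}\label{Eq:dX}
|\nabla_iX|\leq Cg\min\{\pi_r(x_i),r^{-4}\}.
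\end{align}
The vector $y:=X/\sqrt{1+|X|^2/\epsilon^2}$ is a $1$-Lipschitz function of $X$, and $|y|\leq\epsilon$. We apply Eq.~(\ref{Eq:Hardy}) with $\xi_i:=r^2\beta_r(x_i)\,y$. Here $|\dv_i\xi_i|+|\xi_i|^2\leq Cr\pi_r(x_i)$ and $\int\beta_rF\dd\nu=\kappa X+Q_r$, so that
\begin{align*}
\kappa\,y\cdot X\leq\epsilon|Q_r|+\frac g{r^2}\cL+\frac Cr\int\pi_r\dd\nu .
\end{align*}
By Lemma~\ref{Lem:Stress} we obtain, with $C$ independent of $\epsilon$,
\begin{align}\label{Eq:Small}
[y\cdot X]\leq C\epsilon Ar^{-\frac12}+C(1+M)r^{-1}.
\end{align}

For large values of $X$, let $\zeta\in[0,1]$ be a smooth function of $|X|$ which vanishes for $|X|\leq\epsilon/2$ and equals $1$ for $|X|\geq\epsilon$. We apply Eq.~(\ref{Eq:Fr}) to $\zeta h$. If $g$ is small in terms of $\epsilon$, the term $Cg\|\zeta h\|^2$ can be absorbed on the left. Using Eq.~(\ref{Eq:dX}) we find
\begin{align*}
\E\,\zeta^2|X|^2|h|^2\leq Cr^{-2}\cE(\zeta h)\leq C_\epsilon r^{-2}\Big(\cE(h)+\E\,|h|^2\int\pi_r\dd\nu\Big),
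\end{align*}
and hence $[\zeta^2|X|^2]\leq C_\epsilon(1+M)r^{-2}$.

Now $|X|^2\leq2y\cdot X+\zeta^2|X|^2$. Combining the last bound with Eq.~(\ref{Eq:Small}) and Eq.~(\ref{Eq:M}), and using Eq.~(\ref{Eq:Fr}) for $r<64$, we conclude that
\begin{align*}
A\leq C\epsilon A+C_\epsilon(1+\sqrt A).
\end{align*}
We fix $\epsilon$ small enough and obtain $A\leq C$, $M\leq C$ and $[D]\leq Cg$. Together with Eq.~(\ref{Eq:Fr}), this gives $\alpha(s)^{1/2}\leq C\min\{s^{-1/4},g^{1/3}s^{-1/12}\}$. The bound on $\nu_r$ then follows from Eq.~(\ref{Eq:nur}).
\end{proof}

\begin{cor}\label{Cor:W}
The field $W(z):=\|F\|_{H^4(B_z)}+\|b\|_{L^2(B_z)}$ satisfies $[W^2]\leq C\eta^2$.
\end{cor}
\begin{proof}
By the Poincar\'e inequality, $\|F\|_{H^4(B_z)}^2\leq C\big(\pi_1*(|\overline F|^2+D)\big)(z)$, so this part is covered by Theorems~\ref{Th:Force} and~\ref{Th:Density}. By Eq.~(\ref{Eq:Poisson}) we have $b=\nu_2+k_1*\dv F+k_2*\nabla b$, with kernels $k_1,k_2\in L^1(\R^3)$ that represent $-\beta_2*(\cA-1)\Phi$ and $b-\beta_2*b$. The $L^2(B_z)$ norms of $\dv F$ and $\nabla b$ are at most $C\sqrt{D(z)}$, and the claim follows from Theorem~\ref{Th:Density}.
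\end{proof}

\section{Lower Bound on the Excitation Spectrum}\label{Sec:Lower}
Let $f$ be a symmetric eigenfunction of $\cL_N$ with eigenvalue $E>0$ and momentum $P$. The coefficients of $\cL_N$ lie in $W^{4,\infty}$, so $f\in H^6$. We write $f=f(x,Y)$ with $Y=(y_1,\dots,y_{N-1})$. Until Subsection~\ref{Sec:Iteration}, the objects $\E,\cE,\nu,F,\kappa$ and $e$ refer to the $N-1$ particles $Y$. The gradient $\nabla$ and all Sobolev norms refer to $x$, and $\nabla_j$ is the gradient in $y_j$. The eigenvalue equation reads
\begin{align*}
Ef=\cL_{N-1}f-\Delta f+F(x)\cdot\nabla f-g\sum_j\nabla u(x-y_j)\cdot\nabla_jf .
\end{align*}
By Bose symmetry, $\nabla_jf$ and $\nabla f$ agree at $x=y_j$. Adding and subtracting these values, and splitting $\nu=\kappa+(\nu-\kappa)$, we obtain
\begin{align}\label{Eq:Peel}
\big(\cL_{N-1}+e(-i\nabla)-E\big)f=-\cR f-\cS f,
\end{align}
where
\begin{align*}
\cR f(x)&:=\int\nabla u(x-y)\cdot\big(\nabla f(x)-\nabla f(y)\big)\,(\nu-\kappa)(\mathrm dy),\\
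\cS f(x)&:=-g\sum_j\nabla u(x-y_j)\cdot\big((\nabla_jf)(x)-(\nabla_jf)(y_j)\big).
\end{align*}
The Fourier coefficient $f_p:=|\Lambda|^{-1/2}\int e^{-ip\cdot x}f(x,\cdot)\dd x$ is a symmetric function of $Y$ with momentum $P-p$. For general functions of $(x,Y)$ we introduce the pairing
\begin{align*}
\langle f',f\rangle_m:=\sum_pm(p)\,\E\,\overline{f'_p}f_p=\E\int\overline{mf'}\,f\dd x,
\end{align*}
where $mf':=m(-i\nabla)f'$. We also put $\tn f^2:=\fa(f)+\fb(f)$, with
\begin{align}
\fa(f)&:=\E\|\nabla f\|_{H^4}^2\asymp\sum_pm(p)\,e(p)\,\E|f_p|^2,\nonumber\\
\fb(f)&:=\E\sum_j\|\nabla\nabla_jf\|_{H^3}^2\asymp\sum_pm(p)\min\{|p|,1\}\,\cE(f_p).\label{Eq:ab}
\end{align}
The factor $\min\{|p|,1\}$ in Eq.~(\ref{Eq:ab}) is what will keep the errors from accumulating over many phonons. For a covariant field $X\geq0$, applying the definition of $[X]$ to each derivative of $f$ at each point gives
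\begin{align}\label{Eq:Multiplier}
\int\E\,X(z)\|\nabla f\|^2_{H^3(B_z)}\dd z\leq C[X]\,\tn f^2 .
\end{align}

\begin{lem}\label{Lem:Errors}
For all $f,f'$ we have
\begin{align*}
|\langle f',\cR f\rangle_m|\leq C\eta\,\tn{f'}\,\tn f,\qquad|\langle f',\cS f\rangle_m|\leq C\sqrt g\,\tn{f'}\,\fb(f)^{\frac12}.
\end{align*}
\end{lem}
\begin{proof}
Since $m=1/\widehat u$, we have
\begin{align}\label{Eq:R}
\langle f',\cR f\rangle_m=\E\int\overline{mf'}\,F\cdot\nabla f\dd x+\E\int\overline{\nabla f'}\cdot\nabla f\dd(\nu-\kappa).
\end{align}
In the first term we use $\|mf'\|_{H^{-3}}\leq C\|\nabla f'\|_{H^4}$. As $H^3(B_z)$ is an algebra, we also have $\|F\cdot\nabla f\|_{H^3}^2\leq C\int W(z)^2\|\nabla f\|^2_{H^3(B_z)}\dd z$. By Eq.~(\ref{Eq:Pairing}), the integral in the second term is at most $C\int W(z)\|\nabla f'\|_{H^3(B_z)}\|\nabla f\|_{H^3(B_z)}\dd z$. The first claim now follows from Eq.~(\ref{Eq:Multiplier}) and Corollary~\ref{Cor:W}.

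For the second claim, let $h_j$ be $\nabla_jf$ minus its mean in $x$, and let $\widetilde f:=(1-\Delta)^{-2}mf'$. Then
\begin{align*}
\langle f',\cS f\rangle_m=-g\,\E\sum_j\Big(\int\overline{\widetilde f}\;(1-\Delta)^2\big(\nabla u(\cdot-y_j)\cdot h_j\big)\dd x+\overline{\nabla f'(y_j)}\cdot h_j(y_j)\Big).
\end{align*}
The derivatives of $\nabla u$ up to order four are bounded by $C\langle x\rangle^{-3}$. Since $h_j$ has mean zero, the inequalities of Hardy and Sobolev give, uniformly in $L$,
\begin{align*}
\sum_{l\leq4}\big\|\langle\cdot-y_j\rangle^{-1}\nabla^lh_j\big\|_{L^2}+|h_j(y_j)|\leq C\|\nabla h_j\|_{H^3}.
\end{align*}
By the Cauchy--Schwarz inequality in $x$, in $j$ and in $\E$, we obtain
\begin{align*}
|\langle f',\cS f\rangle_m|^2\leq Cg\,\fb(f)\;\E\Big(\int|\widetilde f|^2\,\big(\langle\cdot\rangle^{-4}*\nu\big)\dd x+\int|\nabla f'|^2\dd\nu\Big).
\end{align*}
The symbol $(1+|p|^2)^{-2}m(p)$ is comparable to $|p|\langle p\rangle^3$, and $[\nu(B_0)]\leq C$ by Theorem~\ref{Th:Density}. Hence the first integral contributes at most $C\tn{f'}^2$. So does the second, by the embedding $H^2(B_z)\subset L^\infty(B_z)$ and Eq.~(\ref{Eq:Multiplier}).
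\end{proof}

On slowly varying functions, the commutator $\cR$ is small even at fixed coupling.

\begin{lem}\label{Lem:Low}
Let $t>0$ be small, and assume that $f_p=0$ for $|p|>t$. Then
\begin{align*}
|\langle f',\cR f\rangle_m|\leq Ct^{\frac1{40}}\,\tn{f'}\,\tn f .
\end{align*}
\end{lem}
\begin{proof}
Let $r$ be a power of $2$ with $t^{-1/10}\leq r<2t^{-1/10}$, and split $\nu-\kappa=\nu_r+\sigma$ in the definition of $\cR$. The contribution of $\nu_r$ is given by Eq.~(\ref{Eq:R}) with $F_r$ and $\nu_r$ in place of $F$ and $\nu-\kappa$. We have $\nabla^lF_r=(\nabla^l\beta_r)*F_{r/2}$. By Theorem~\ref{Th:Density} and the proof of Lemma~\ref{Lem:Errors}, this contribution is therefore at most $Cr^{-1/4}\tn{f'}\tn f$.

Both $\sigma$ and $\sigma\nabla f$ contain only frequencies $|p|\geq\frac1{2r}$. In the contribution $\cR_\sigma f$ of $\sigma$, we may thus replace $\nabla u$ by $k_r:=\nabla u-\beta_{4r}*\nabla u$ and integrate over $y\in\R^3$. For $0\leq l\leq3$ we have $|\nabla^lk_r(x)|\leq C\langle x/r\rangle^{-9}$, and $\nabla f=\beta_{1/t}*\nabla f$ implies
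\begin{align*}
\big|\nabla_x^l\big(\nabla f(x)-\nabla f(y)\big)\big|\leq Ct\,\langle x-y\rangle^5\big(\pi_{1/t}*|\nabla f|\big)(x).
\end{align*}
Consequently $|\nabla^l\cR_\sigma f|\leq Ct\,X\,\big(\pi_{1/t}*|\nabla f|\big)$, where
\begin{align*}
X(x):=\int_{\R^3}\langle(x-y)/r\rangle^{-9}\langle x-y\rangle^5\,|\sigma|(\mathrm dy).
\end{align*}
Since $|\sigma|\leq\nu+\kappa+|\nu_r|$, Theorem~\ref{Th:Density} gives $[X^2]^{1/2}\leq Cr^8$. By Jensen's inequality we get $\E\|\cR_\sigma f\|_{H^3}^2\leq Ct^2r^{16}\tn f^2$. This concludes the proof, as $\E\|mf'\|_{H^{-3}}^2\leq C\tn{f'}^2$ and $tr^8\leq Ct^{1/5}$.
\end{proof}

We can now remove one phonon together with one particle.

\begin{cor}\label{Cor:Recursion}
For every eigenvalue $E>0$ of $\cL_N$ with momentum $P$, there is a $p\in\Lambda^*\setminus\{0\}$ such that
\begin{align}\label{Eq:Rec1}
E\geq\big(1-C\eta\min\{|p|,1\}\big)E_{N-1}(P-p)+(1-C\eta)\,e(p).
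\end{align}
There is a constant $c_0>0$ such that, if $t$ is small and $E<c_0t$, then there is also a $p\in\Lambda^*$ with $0<|p|\leq t$ and
\begin{align}\label{Eq:Rec2}
E\geq\big(1-Ct^{-\frac1{40}}|p|\big)E_{N-1}(P-p)+\big(1-Ct^{\frac1{40}}\big)\,e(p).
\end{align}
\end{cor}
\begin{proof}
The eigenfunction $f$ is symmetric and not constant, so $f_p\neq0$ for some $p\neq0$. We pair Eq.~(\ref{Eq:Peel}) with $f$. Lemma~\ref{Lem:Errors} and Eq.~(\ref{Eq:ab}) give
\begin{align*}
\sum_{p\neq0}m(p)\Big\{\big(1-C\eta\min\{|p|,1\}\big)\cE(f_p)+\big((1-C\eta)e(p)-E\big)\E|f_p|^2\Big\}\leq0 .
\end{align*}
Some term with $f_p\neq0$ is therefore non-positive. Since $\cE(f_p)\geq E_{N-1}(P-p)\,\E|f_p|^2$, this proves Eq.~(\ref{Eq:Rec1}).

For the second claim let $\tau:=t^{1/40}$, and split $f=f_<+f_>$ according to $|p|\leq t$ or $|p|>t$. We pair Eq.~(\ref{Eq:Peel}) with $\tau f_<+f_>$. By Lemmas~\ref{Lem:Errors} and~\ref{Lem:Low}, the right hand side is at most
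\begin{align*}
C\big(\tau\tn{f_<}+\tn{f_>}\big)\big(\tau\tn{f_<}+\eta\tn{f_>}+\fb(f_<)^{\frac12}\big)\leq\delta\tn{f_>}^2+C_\delta\big(\tau^2\fa(f_<)+\fb(f_<)\big)
\end{align*}
for any fixed $\delta>0$, once $\eta$ is small. For a suitable $\delta$ we obtain
\begin{align*}
&\tau\sum_{0<|p|\leq t}m(p)\Big\{\big(1-C\tau^{-1}|p|\big)\cE(f_p)+\big((1-C\tau)e(p)-E\big)\E|f_p|^2\Big\}\\
&\qquad\qquad+\sum_{|p|>t}m(p)\big(\tfrac12e(p)-E\big)\E|f_p|^2\leq0 .
\end{align*}
Choose $c_0$ such that $e(p)\geq2c_0|p|$ for all $p$. Then the coefficients in the second sum are strictly positive, and Eq.~(\ref{Eq:Rec2}) follows as before.
\end{proof}

\subsection{Proof of the Lower Bounds in Theorems \ref{Th:Landau} and \ref{Th:Sound}}\label{Sec:Iteration}
Let $E_*,v>0$. Suppose that for $N-E_*L/v\leq N'\leq N$, every eigenvalue $0<E'<E_*$ of $\cL_{N'}$, with momentum $P'$, admits a $p\neq0$ such that
\begin{align}\label{Eq:Step}
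E'\geq E_{N'-1}(P'-p)+v|p| .
\end{align}
We start from an eigenvalue $0<E<E_*$ of $\cL_N$ with momentum $P$, and apply Eq.~(\ref{Eq:Step}) repeatedly. Each step lowers the energy by at least $2\pi v/L$. After at most $E_*L/(2\pi v)$ steps we therefore reach the eigenvalue zero, which has momentum zero. The removed momenta add up to $P$, and there is at least one of them. Hence
\begin{align}\label{Eq:Iterated}
E\geq v\max\{|P|,2\pi/L\}.
\end{align}

It remains to verify Eq.~(\ref{Eq:Step}). Below we have $v\geq c$ and $E_*\leq g^{-1/6}$, so the parameter $\kappa':=g(N'-1)/|\Lambda|$ satisfies
\begin{align*}
0\leq\kappa-\kappa'\leq CgE_*L^{-2}+gL^{-3}.
\end{align*}
In particular $\kappa'\in[\kappa_1/2,\kappa_2]$, and Corollary~\ref{Cor:Recursion} applies. The dispersion law at $\kappa'$ is at least $\kappa'/\kappa$ times the one at $\kappa$. In Eq.~(\ref{Eq:Rec1}) and Eq.~(\ref{Eq:Rec2}) the prefactor of $E_{N'-1}(P'-p)$ is at least $\frac12$, so this energy is at most $2E_*$.

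For $E_*:=g^{-1/6}=\eta^{-1/2}$, Eq.~(\ref{Eq:Rec1}) thus implies Eq.~(\ref{Eq:Step}) with
\begin{align*}
v=(1-C\eta)v_{\mathrm L}-C\eta E_*\geq(1-Cg^{\frac16})v_{\mathrm L}.
\end{align*}
This proves Eq.~(\ref{Eq:Main}).

Next let $E>0$ be a small eigenvalue, and put $t:=2E/c_0$ and $E_*:=c_0t$. By Eq.~(\ref{Eq:Main}) we have $L^{-1}\leq Ct$, and so $\kappa-\kappa'\leq Ct$. Since $e(p)\geq(1-Ct)c_s|p|$ for $|p|\leq t$, Eq.~(\ref{Eq:Rec2}) implies Eq.~(\ref{Eq:Step}) with $v=(1-Ct^{1/40})c_s$. We conclude that
\begin{align}\label{Eq:SoundLower}
E\geq\big(1-CE^{\frac1{40}}\big)\,c_s\max\{|P|,2\pi/L\}.
\end{align}
After enlarging $C$, this holds for every eigenvalue $E>0$.\qed

\section{Upper Bound}\label{Sec:Upper}
We use Feynman's trial state $\rho_P$ \cite{Fe} and bound its energy by the next sum rule, in the spirit of \cite{Pu}. Let $0<|P|\leq K$. We have $\cE(\rho_P)=N|P|^2$, and the Cauchy--Schwarz inequality gives
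\begin{align}\label{Eq:Feynman}
E_N(P)\leq\frac{|P|^2}{S_N(P)}=\frac{\cE(\rho_P)}{\E|\rho_P|^2}\leq\frac{\E|\cL\rho_P|^2}{N|P|^2}.
\end{align}
By Bochner's identity $\E|\cL f|^2=\E\big(|\nabla^2f|^2+\overline{\nabla f}\cdot\nabla^2\mathcal U\,\nabla f\big)$, with derivatives in all $3N$ variables,
\begin{align*}
\E|\cL\rho_P|^2=N|P|^4+g\,\E\sum_{i,j}\big(1-\cos P\cdot(x_i-x_j)\big)\,(P\cdot\nabla)^2u(x_i-x_j).
\end{align*}
Let $\gamma(q):=|P|^{-2}(P\cdot q)^2\widehat u(q)$ with $\gamma(0):=0$, and let $d(q):=\frac12\gamma(q+P)+\frac12\gamma(q-P)-\gamma(q)$. In Fourier space, the right hand side of Eq.~(\ref{Eq:Feynman}) equals
\begin{align*}
|P|^2+\frac g{N|\Lambda|}\sum_qd(q)\,\E|\rho_q|^2=e(P)+\frac g{N|\Lambda|}\sum_{q\neq0}d(q)\,\E|\rho_q|^2 .
\end{align*}
We have $|d(q)|\leq C_K|P|^2\widehat u(q)$. Indeed, for $|q|\geq2|P|$ this follows from $|\nabla^2\gamma|\leq C\widehat u$, and for $|q|<2|P|$ it follows from $|\gamma(q')|\leq C|q'|$ and $\widehat u(q)\geq c_K/|P|$. Furthermore,
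\begin{align*}
\frac1{|\Lambda|}\sum_{q\neq0}\widehat u(q)\,\E|\rho_q|^2=Nu(0)+\frac2g\,\E\,\mathcal U\leq Nu(0).
\end{align*}
Here $\E\,\mathcal U\leq0$, because the mean of $\mathcal U$ in the measure proportional to $e^{-s\mathcal U}$ decreases in $s$ and vanishes at $s=0$. Altogether,
\begin{align}\label{Eq:Upper2}
E_N(P)\leq\frac{|P|^2}{S_N(P)}\leq e(P)+C_Kg|P|^2,
\end{align}
which proves Eq.~(\ref{Eq:Upper}) and completes the proof of Theorem~\ref{Th:Landau}.

\begin{proof}[Proof of Theorem \ref{Th:Sound}]
For $0<|P|\leq1$, the right hand side of Eq.~(\ref{Eq:Upper2}) is at most $c_s|P|+C|P|^2$. Inserting $E=E_N(P)\leq C|P|$ in Eq.~(\ref{Eq:SoundLower}) gives the statement on $E_N(P)$. The statement on $S_N(P)$ then follows from Eq.~(\ref{Eq:Upper2}) and Eq.~(\ref{Eq:Main}). Taking $|P|=2\pi/L$ shows that the gap is at most $2\pi c_s/L+CL^{-2}$, and Eq.~(\ref{Eq:SoundLower}), applied to the first excited eigenvalue, provides the matching lower bound.
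\end{proof}

\appendix
\section{Auxiliary Results}\label{Sec:App}
\begin{lem}\label{Lem:Kernels}
\textup{(i)} We have $|\nabla\pi_t|\leq\frac2t\pi_t$, $|\nabla^j\pi_t|\leq C_jt^{-j}\pi_t$ and $\pi_t(x)\leq C\langle(x-y)/t\rangle^4\pi_t(y)$, with universal constants. For $s\leq t$ we have $\pi_s*\pi_t=\pi_{s+t}\leq2\pi_t$. If a symbol is supported in $\{|p|\leq C/t\}$ and its derivatives of order $j$ are $O(t^j)$, then its kernel is bounded by $C\pi_t$.

\textup{(ii)} We have $\omega\asymp\phi\asymp\langle x\rangle^2e^{-|x|}$ and $|\nabla^j\phi|+|\nabla^j\omega|\leq C\phi$ for $j\leq5$. Moreover $\theta>0$ and $\theta+|\cA\theta|\leq Ce^{-3|x|/2}$. These constants are universal as well.

\textup{(iii)} We have $m(p)\asymp|p|\langle p\rangle^7$ and $|\nabla^jm(p)|\leq C_j|p|^{-j}m(p)$. For $j\leq5$ we have $|\nabla^ju(x)|\leq C\langle x\rangle^{-2-j}$, where $|x|$ is the distance on the torus. For $r\geq1$ and $l\leq3$, the kernel $k_r$ on $\R^3$ with symbol $ip\,\widehat u(p)(1-\widehat\beta(4rp))$ satisfies $|\nabla^lk_r(x)|\leq C\langle x/r\rangle^{-9}$.
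\end{lem}
\begin{proof}
Part (i) follows from $\pi_t(x)=\pi^{-2}t(t^2+|x|^2)^{-2}$ and, for the last statement, from integration by parts.

For (ii) we use $\phi(x)=\frac1{192\pi}(3+3|x|+|x|^2)e^{-|x|}$, whose first non-smooth Taylor term is a multiple of $|x|^5$. Both $\theta$ and $\cA\theta$ are linear combinations of the positive kernels with symbols $(1+|p|^2/4)^{-l}$, $4\leq l\leq8$, each of which is a polynomial in $|x|$ times $e^{-2|x|}$. The statements on $\omega=\phi*\theta$ follow.

In (iii), the bounds on $m$ are immediate from Eq.~(\ref{Eq:u}). The symbol $\widehat u(p)(1-\widehat\beta(p))$ differs from $\widehat\phi$ by a Schwartz function. For $s=1,2,4,\dots$, the symbol $\widehat u(p)(\widehat\beta(sp)-\widehat\beta(2sp))$ has a kernel whose derivatives of order $j$ are bounded by $Cs^{-2-j}\langle x/s\rangle^{-10}$. On the torus only $s\leq L$ contribute, and for these the bound survives periodization. Summing over $s\leq L$, respectively $s\leq4r$, gives the bounds on $u$ and $k_r$.
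\end{proof}

\end{document}
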